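\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{subsubsection}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
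\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Equidistribution of root numbers]{On the equidistribution of root numbers in families of $\ell$-adic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the root numbers in a family of symplectic $\ell$-adic Galois representations of a global function field of odd characteristic. The field is fixed and the height of the parameter tends to infinity. If the constant field is larger than an explicit bound, we prove that the root numbers are equidistributed in all congruence classes if and only if a cycle obtained from the characteristic cycle is not divisible by $2$. The ramification of the family is arbitrary.

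As an application, over such a field, half of the hyperelliptic curves of given genus with a rational Weierstrass point and half of the smooth plane curves of given degree have root number $-1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The sign in the functional equation of an abelian variety is expected to take its two values equally often in any sufficiently general family ordered by height. In this paper, we prove this over a global function field whose constant field is large and of odd order. We use the singular support of Beilinson \cite{Bei16} and the characteristic cycle of T.~Saito \cite{Sai17} to determine exactly which families are sufficiently general.

\subsection{Root numbers in families}
\subsubsection{}\label{family}
Let $k$ be a finite field of odd characteristic $p$ with $q$ elements. Let $C$ be a smooth projective geometrically connected curve over $k$ with function field $K$. Fix positive integers $w_1,\dots,w_r$ with $r\ge2$, put $w=\max w_i$, and let $\Gm$ act on $\A^r$ by $\lambda\cdot x=(\lambda^{w_i}x_i)_i$. Let $\Delta\in K[x_1,\dots,x_r]$ be non-constant, squarefree and homogeneous for these weights. For a small enough dense open $T\subset C$, we put $X=T\times\A^r$ and $X^\circ=\{\Delta\ne0\}\subset X$.

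By a \emph{family} we mean a lisse $\Ql$-sheaf $\cF$ on $X^\circ$ with a perfect alternating pairing $\cF\otimes\cF\to\Ql(1)$, such that the pull-backs of $\cF$ to $\Gm\times X^\circ$ by the action and by the projection are isomorphic. An example is the rational Tate module of a $\Gm$-equivariant polarized abelian scheme.

\subsubsection{}
For a line bundle $\cL$ on $C$, put $\Gamma(\cL)=\bigoplus_iH^0(C,\cL^{\otimes w_i})$. An element $f=(f_i)$ is \emph{minimal} if there is no closed point at which each $f_i$ vanishes to order $\ge w_i$. The minimal elements represent the $K$-points of height $q^{\deg\cL}$ of the weighted projective stack. If $\Delta(f)\neq0$, the fiber of $\cF$ at $f$ is a Galois representation $\rho_f$ of $K$. Let $\cF_f$ be its middle extension to $C$. The \emph{root number}
\begin{equation}\label{eq:W}
W(f)=\prod_{i=0}^2\det\bigl(-\mathrm{Frob}_k;H^i(C_{\bar k},\cF_f)\bigr)^{(-1)^{i+1}}
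\end{equation}
equals $\pm1$ by Poincar\'e duality. It is the sign in the functional equation of the $L$-function of $\rho_f$. We put $W(f)=0$ if $\Delta(f)=0$.

\subsubsection{}
The average of the root number is one of the invariants attached to a geometric family by Sarnak, Shin and Templier \cite[\S1]{SST16}. Over $\mathbb Q$, Helfgott \cite{Hel04} shows that it vanishes for a one-parameter family of elliptic curves with a multiplicative fiber, assuming Chowla's conjecture and a conjecture on squarefree values. For a general family the problem is open.

Over function fields, equidistribution for $q\to\infty$ with the height fixed is a question about monodromy groups (cf. \cite{Kat05}). For fixed $q$, the direct analogue of Helfgott's statement is false: B.~Conrad, K.~Conrad and Helfgott \cite{CCH05} construct a non-isotrivial family of elliptic curves with multiplicative fibers and constant root number. On the other hand, Sawin and Shusterman \cite{SS22a,SS22b} prove Chowla's conjecture for separable polynomials in one variable over $\mathbb F_q[t]$, when $q$ is large in terms of $p$ and the degree.

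\subsection{Main results}
\subsubsection{}
Let $J$ be the scheme of $1$-jets of sections of $X\to T$. In Definition \ref{def:cycle}, we use the characteristic cycle of the intermediate extension of $\cF$ to define a cycle $\Sigma(\cF)$ of codimension $2$ on $J$. We call $\cF$ \emph{odd} if a component of $\Sigma(\cF)$ dominating $T$ has odd multiplicity, and \emph{even} otherwise. We also define an integer $d=d(\cF)$, which is the ordinary degree of $\Delta$ if $\cF$ is tamely ramified along the components of $\Delta=0$. We put
\begin{equation}
q_0=(4d+13)^{40rdw(r+4d)}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\cF$ be a family as in \ref{family}.
\begin{enumerate}
\item Assume that $\cF$ is odd and $q>q_0$. Then for every effective divisor $M$ on $C$, we have
\[
\lim_{\deg\cL\to\infty}\ \max_{a\in\Gamma(\cL)}\ \frac1{\#\Gamma(\cL)}\Bigl|\sum_{f\in\Gamma(\cL),\ f\equiv a\bmod M}W(f)\Bigr|=0.
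\]
Among the minimal elements of $\Gamma(\cL)$, the proportion with $W(f)=1$ and the proportion with $W(f)=-1$ both tend to $1/2$.
\item Assume that $\cF$ is even. Then for every $\eta>0$ there is an effective divisor $M$ with the following property. If $\deg\cL$ is large, then on a subset of $\Gamma(\cL)$ of proportion $\ge1-\eta$, the sign $W(f)$ depends only on $f\bmod M$.
\end{enumerate}
\end{theorem}

An extension of $k$ preserves the parity of $\cF$ and does not increase $q_0$. Hence the theorem applies to every family after a finite extension of constants. For tame families, $q_0$ does not depend on $p$, on $C$ or on the rank, so large prime fields are allowed. The theorem leaves open the case $p=2$ and the case of odd families with $q\le q_0$.

\begin{corollary}\label{cor:main}
In each of the following cases, the root numbers $1$ and $-1$ both occur with density $1/2$ when the parameters are ordered by height.
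\begin{enumerate}
\item The Jacobians of the curves $y^2=z^{2g+1}+x_1z^{2g-1}+\dots+x_{2g}$ over $K$, for $g\ge2$ and $q$ larger than a constant depending only on $g$.
\item The middle cohomology of the smooth hypersurfaces of degree $m\ge3$ in $\PP^{N+1}_K$, for $N$ odd and $q$ larger than a constant depending only on $m$ and $N$.
\item The fibers $A_u$, $u\in\PP^1(K)$, of an abelian variety $A$ over $K(u)$ which has semi-abelian reduction of odd toric rank at a closed point of $\PP^1_K$ separable over $K$, for $q>q_0$.
\end{enumerate}
\end{corollary}

Trihan and Yasuda \cite{TY14} prove that the root number of an abelian variety over $K$ gives the parity of its $\ell^\infty$-Selmer corank for every prime $\ell$. Thus this parity is also equidistributed in (1), in (3), and in (2) for plane curves.

\subsubsection{}
We describe the proof. A congruence class in $\Gamma(\cL)$ is an affine space $V$. On the open set $U\subset V$ of transversal sections, the root number is, up to a constant sign, the trace function of the determinant of cohomology $\cE$. We compute the ramification of $\cE$ along $V\setminus U$ from Saito's Milnor formula and Serre's congruence for the conductor of an orthogonal representation (Theorem \ref{thm:parity}). The main step is Theorem \ref{thm:vanishing}: the cohomology of any non-trivial quadratic local system on $U$ vanishes in a range of degrees linear in $\deg\cL$. We bound the remaining Betti numbers by the method of Katz \cite{Kat01}, and we remove the non-transversal sections by Poonen's sieve \cite{Poo03}.

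Combining a vanishing range with a bound for Betti numbers is a familiar strategy (cf. \cite{SS22a,SS22b}). Vanishing ranges for local systems related to the M\"obius function have recently been obtained by Ellenberg and Shusterman \cite{ES26}, by Ma \cite{Ma26}, and by Gou, Wang and Xu \cite{GWX26}. The last of these concerns discriminants of polynomials in affine families and is the closest to Theorem \ref{thm:vanishing}. We do not use these results.

\subsection*{Notation and Conventions}
\begin{enumerate}
\item We fix a prime $\ell\ne p$ and an algebraic closure $\bar k$ of $k$. The genus of $C$ is $g_C$.
\item We fix $t\in K$ with $K/k(t)$ separable and write $f'=df/dt$. We always take $T$ so small that $t\colon T\to\A^1$ is defined and \'etale.
\item The word \emph{homogeneous} refers to the weights $w_i$, while $\deg$ of a polynomial is its ordinary total degree.
\item We write ULA for universally locally acyclic. For a conical subset or cycle $\Lambda$ in a vector bundle, $\PP(\Lambda)$ denotes its projectivization.
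\end{enumerate}

\section{Determinant of cohomology on spaces of sections}

\subsection{Singular support and characteristic cycle}
\subsubsection{}
Let $\cA$ be a constructible complex with coefficients in a finite field $\mathbb F$ of characteristic $\ell$, on a smooth variety $X$ over $k$ or $\bar k$. Its singular support $SS(\cA)\subset T^*X$ is closed, conical and of pure dimension $\dim X$, and $CC(\cA)$ is an integral combination of its components. A morphism $h\colon Y\to X$ of smooth varieties is \emph{transversal} if $dh$ kills no non-zero element of $Y\times_XSS(\cA)$. We then put $h^\circ SS(\cA)=dh(Y\times_XSS(\cA))$. It is \emph{properly transversal} if moreover $\dim Y\times_XSS(\cA)\le\dim Y$.

\begin{theorem}[Beilinson, T.~Saito]\label{thm:BS}
Let $h\colon Y\to X$ be transversal.
\begin{enumerate}
\item $($\cite[Theorem 1.3]{Bei16}, \cite[\S4]{Sai17}$)$ Let $g\colon Y\to Y'$ be a smooth morphism such that $dg$ sends no non-zero covector into $h^\circ SS(\cA)$. Then $h^*\cA$ is ULA over $Y'$.
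\item $($\cite[Proposition 8.13]{Sai17}$)$ The map $h^*\cA\otimes Rh^!\mathbb F\to Rh^!\cA$ is an isomorphism.
\item $($\cite[Theorem 7.6]{Sai17}$)$ If $h$ is properly transversal, then $\pm CC(h^*\cA)$ is the push-forward by $dh$ of the pull-back of $CC(\cA)$ to $Y\times_XT^*X$.
\item $($\cite[Theorem 5.9]{Sai17}$)$ If $x$ is an isolated characteristic point of $s\colon X\to\A^1$, then $-\mathrm{dimtot}\,R\Phi_x(\cA,s)=(CC(\cA),ds)_x$.
\item $($\cite[Proposition 5.14]{Sai17}$)$ If $\cA$ is perverse, then $SS(\cA)$ is the support of $CC(\cA)$.
\end{enumerate}
\end{theorem}

\subsubsection{}
We return to the notation of \ref{family}. Let $\cP$ be the complex on $X$ such that $\cP[r+1]$ is the intermediate extension of $\cF[r+1]$. The pairing on $\cF$ extends uniquely to a perfect pairing $\cP\otimes\cP\to\Ql(1)$, which is skew-symmetric by uniqueness.

The intermediate extension of a lattice in $\cF[r+1]$ is torsion-free, so its reduction $\overline{\cP}[r+1]$ is perverse. We put $CC(\cP)=CC(\overline\cP)$ and $SS(\cP)=SS(\overline\cP)$. The cycle is independent of the lattice (cf. \cite[\S5]{UYZ20}), and so is $SS(\cP)$ by Theorem \ref{thm:BS}(5). In particular both are invariant under the action of $\Gm$ on $X$. Assertions (1)--(4) pass from $\overline\cP$ to $\cP$.

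\subsection{The tangency cycle}
\subsubsection{}
We identify $J$ with $T\times\A^r\times\A^r$, so that the jet of a section $f$ at $\tau$ is $j^1f(\tau)=(\tau,f(\tau),f'(\tau))$. We give the coordinate $y_i$ on the last factor the weight $w_i$. A point $(\tau,x,y)$ defines the tangent vector $\partial_t+\sum y_i\partial_{x_i}$ of $X$ at $(\tau,x)$. Let $Q\subset\PP(T^*X)\times_XJ$ be the locus where the covector kills this vector. In the diagram
\begin{equation}
\PP(T^*X)\xleftarrow{\ \pr_1\ }Q\xrightarrow{\ \pr_2\ }J,
\end{equation}
$\pr_1$ is an $\A^{r-1}$-bundle over the complement of the section $[dt]$, and $\pr_2$ is a $\PP^{r-1}$-bundle.

\begin{definition}\label{def:cycle}
The \emph{tangency cycle} of $\cF$ is
\[
\Sigma(\cF)=\pr_{2*}\pr_1^*\,\PP(CC(\cP)).
\]
It has dimension $2r-1$, that is, codimension $2$ in $J$.
\end{definition}

\subsubsection{}\label{Theta}
Let $\Xi\subset J$ be the union of $\pr_2\pr_1^{-1}\PP(SS(\cP))$ and the inverse images of the supports of the sheaves $\cH^i(\cP)$, $i\neq0$. It is closed, $\Gm$-stable, of codimension $\ge2$, and contained in $\{\Delta=0\}$. By graded prime avoidance, there is a homogeneous $\Theta\in K[x,y]$ which is prime to $\Delta$ and vanishes on the generic fiber of $\Xi\to T$. We fix such a $\Theta$ of least degree and put
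\[
d=d(\cF)=\max(\deg\Delta,\deg\Theta).
\]
We write $\Theta(f)$ for $\Theta(f,f')$. For a function $\varphi$ on $X$, we put $\partial\varphi=\partial_t\varphi+\sum y_i\partial_{x_i}\varphi$, which is a function on $J$.

\begin{lemma}\label{lem:criterion}
Let $D$ be an irreducible component of $\{\Delta=0\}$ dominating $T$.
\begin{enumerate}
\item If $CC(\cP)$ has a component of odd multiplicity with base $D$ which is not contained in the line bundle spanned by $dt$, then $\cF$ is odd.
\item If $D_K$ is geometrically reduced, $\cF$ is tamely ramified along $D$, and the inertia invariants have odd codimension in $\cF$, then $\cF$ is odd.
\item If $\cF$ is tamely ramified along every such $D$, then $d=\deg\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The fiber of $SS(\cP)$ at a general point of $D$ is a finite union of lines. Distinct lines other than $\langle dt\rangle$ define distinct affine hyperplanes in the fiber of $J$. Hence the given component contributes a component of $\Sigma(\cF)$ to which no other one contributes, and $\pr_2$ is generically injective on it. The degree is a power of $p$, which is odd.

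(2) Let $a$ be the codimension of the invariants. Near a point of $D$ where $\{\Delta=0\}$ is smooth over $k$, Abhyankar's lemma shows that $\cP$ is a sheaf whose restriction to $D$ is lisse of rank $\rank\,\cF-a$. By \cite[Theorem 7.14]{Sai17}, we have there
\begin{equation}\label{eq:tame}
\pm CC(\cP)=\rank\,\cF\cdot[T^*_XX]+a\,[T^*_DX].
\end{equation}
Since $D$ is generically smooth over $T$, its conormal line is not $\langle dt\rangle$, and (1) applies.

(3) The function $\partial\Delta$ vanishes on all jets over the singular points of $\{\Delta=0\}$. By \eqref{eq:tame}, it vanishes on the rest of $\Xi$, after shrinking $T$. It is homogeneous of degree $\le\deg\Delta$. It is prime to $\Delta$ because the reduced scheme $\{\Delta=0\}$ is generically smooth over $k$.
\end{proof}

\subsection{Spaces of sections}
\subsubsection{}\label{setup}
The quotient of $\mathrm{Pic}(C)$ by the class of the polar divisor $(t)_\infty$ is finite. So we may assume that $\cL=\cO(A)$ with $A=A_0+\kappa(t)_\infty$, where $A_0$ lies in a fixed finite set and $\kappa\to\infty$. We put $n=\deg A$ and regard the elements of $\Gamma(\cL)$ as points of $K^r$.

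Put $Z=\{\Delta=\Theta=0\}\subset J$, with its reduced structure, and $S=C\setminus T$. We take $S$ so large that the following hold: it contains the supports of the $A_0$; the coefficients of $\Delta$ and $\Theta$ are regular on $T$; the polynomial $\Delta$ is non-zero on each fiber of $X\to T$; the set $Z$ contains $\Xi$ and has codimension $\ge2$ in each fiber of $J\to T$. These conditions are preserved when $S$ is enlarged. The irreducible components $Z_\beta$ of $Z_{\bar k}$ then have codimension $2$, dominate $T_{\bar k}$ and are $\Gm$-stable. We write
\begin{equation}
\Sigma(\cF)_{\bar k}=\sum_\beta m_\beta[Z_\beta].
\end{equation}
Thus $\cF$ is odd if and only if some $m_\beta$ is odd.

\subsubsection{}
Let $v\in S$. Let $\cO_v$ be the complete local ring, $\pi_v$ a uniformizer and $\breve\cO_v=\bar k[[\pi_v]]$. The map $f\mapsto\pi_v^{\ord_vA}\cdot f$ sends $\Gamma(\cL)$ into $\cO_v^r$ and does not change the local Galois representation. We call a class in $(\cO_v/\pi_v^e)^r$ \emph{good} if $\ord_v\Delta(x)$ is finite and constant, and the Swan conductor of the fiber $\cF_x$ is constant, as $x$ runs through its lifts to $\breve\cO_v^r$.

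\begin{lemma}\label{lem:good}
The proportion of good classes modulo $\pi_v^e$ tends to $1$ as $e\to\infty$.
\end{lemma}
\begin{proof}
The set $\{\Delta=0\}\subset\cO_v^r$ has measure zero. So it is enough to show that any $a\in\cO_v^r$ with $\Delta(a)\ne0$ lies in a good class for large $e$. Let $Y\to X^\circ$ be a finite Galois covering trivializing the reduction of a lattice in $\cF$. The Swan conductor of $\cF_x$ depends only on the torsor $Y_x$. Over the fraction field of $\breve\cO_v$, the scheme of isomorphisms between $Y$ and the constant torsor $Y_a$ is \'etale over $X^\circ$ and has a rational point above $a$. By the implicit function theorem, it has one above every $x$ close to $a$.
\end{proof}

\subsubsection{}\label{V}
Until the end of Section \ref{sec:coh}, we fix $M=e\sum_{v\in S}[v]$ and a class modulo $M$ which is good at each $v\in S$. We assume that $n$ is large. Both this condition and the symbol $O(1)$ may depend on $\cF$, $t$, the $A_0$ and $M$. Let $V$ be the affine space over $k$ of the elements of $\Gamma(\cL)$ in the given class. By the Riemann--Roch theorem, we have:
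\begin{itemize}
\item[(RR)] If $G$ is an effective divisor on $C_{\bar k}$ of degree $\le n-\deg M-2g_C$, then any lift of a class modulo $M$ to a class modulo $M+G$ is represented by an element of $\Gamma(\cL)\otimes\bar k$.
\end{itemize}
In particular $j^1\colon V\times T\to J$ is an affine bundle, and the evaluation map $\ev\colon V\times T\to X$ is smooth.

The order of $\Delta(f)$ at each point of $S$ is constant on $V$. So the zero scheme $\cD\subset V\times T$ of $\Delta(f)$ is closed in $V\times C$ and finite over $V$. Put $I_\beta=(j^1)^{-1}(Z_\beta)\subset\cD_{\bar k}$. It is irreducible of dimension $\dim V-1$, and its image $H_\beta$ in $V_{\bar k}$ is an irreducible divisor. Let $U\subset V$ be the complement of the $H_\beta$. It is the affine open set where $\Delta(f)$ and $\Theta(f)$ have no common zero on $T$.

\begin{definition}
A $2$-jet $(\tau,f(\tau),f'(\tau),f''(\tau))$ is \emph{simple of type $\beta$} if $j^1f(\tau)$ is a smooth point of $Z$ lying on $Z_\beta$, and the tangent vector $(1,f'(\tau),f''(\tau))$ of the curve $j^1f$ is not tangent to $Z_\beta$.
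\end{definition}

\begin{lemma}\label{lem:simple}
The simple $2$-jets of type $\beta$ form a dense $\Gm$-stable open subset of $Z_\beta\times\A^r$. For a general $f\in H_\beta$, the curve $j^1f$ meets $Z$ above a single point $z\in T$, and the $2$-jet of $f$ at $z$ is simple of type $\beta$.
\end{lemma}
\begin{proof}
The condition is open and $\Gm$-stable. The closure of the image of $Z_\beta$ in $X$ is a proper subvariety. Choose a function $\varphi$ vanishing on it such that $d\varphi\neq0$ at its general point. If $\partial\varphi$ is not zero on $Z_\beta$, then $d\varphi$ does not kill $(1,f',f'')$ at a general point. Otherwise some $\partial_{x_i}\varphi$ is generically non-zero on $Z_\beta$. In that case the function $\partial\varphi$ vanishes on $Z_\beta$, and its differential does not kill $(1,f',f'')$ for general $f''$. This proves the first assertion.

By (RR), the map from $V\times T$ to the space of $2$-jets is surjective, and meeting $Z$ above two given points is a condition of codimension $4$ on $f$. The second assertion follows.
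\end{proof}

\subsection{Ramification of the determinant}
\subsubsection{}
The complex $\ev^*\cP$ is a lisse sheaf outside $\cD$. We extend it to a complex $\cG$ on $V\times C$ by taking the non-derived direct image near $V\times S$. The pairing extends to a skew-symmetric pairing $\cG\otimes\cG\to\Ql(1)$. Let $\pi\colon V\times C\to V$ be the projection.

\begin{proposition}\label{prop:G}
Outside $(j^1)^{-1}(Z)$, the complex $\cG$ is ULA over $V$, and its restriction to each geometric fiber of $\pi$ is a middle extension sheaf.
\end{proposition}
\begin{proof}
Let $(f,\tau)\in V\times T$ with $j^1f(\tau)\notin\Xi$. No non-zero covector in $SS(\cP)$ kills the tangent vector of the section $f$ at $\tau$. So $\cG$ is ULA near $(f,\tau)$ by Theorem \ref{thm:BS}(1), and $f\colon T\to X$ is transversal near $\tau$. There $f^*\cP$ is a sheaf by the definition of $\Xi$, and $f^*\cP[1]$ is geometrically self-dual by Theorem \ref{thm:BS}(2). Hence its local cohomology groups $H^0_\tau$ and $H^1_\tau$ vanish, which says that it is a middle extension.

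Near $V\times S$, let $\iota$ be the inclusion of $V\times T$ and put $\cG^\circ=\ev^*\cF$. The Swan conductors on the fibers are constant because the class is good. By the theorem of Deligne and Laumon \cite[Th\'eor\`eme 2.1.1]{Lau81}, $\iota_!\cG^\circ$ is ULA. The relative dual of a ULA complex is ULA and commutes with base change \cite[Proposition 3.4]{HS23}. Since $\cG^\circ$ is self-dual, $R\iota_*\cG^\circ$ has these two properties. Its restriction to $V\times S$ is then ULA over $V$, so it has lisse cohomology sheaves. It follows that $\iota_*\cG^\circ$ is ULA and commutes with base change.
\end{proof}

\subsubsection{}\label{E}
By Proposition \ref{prop:G}, the sheaves $R^i\pi_*\cG$ are lisse on $U$. We put
\begin{equation}
\cE=\bigotimes_i\bigl(\det R^i\pi_*\cG|_U\bigr)^{\otimes(-1)^{i+1}}.
\end{equation}
The trace of Frobenius on $\cE$ at $f\in U(k)$ is $(-1)^\chi W(f)$, where $\chi$ is the constant Euler characteristic of the fibers. The same holds over each finite extension of $k$. Hence $\cE^{\otimes2}$ is trivial by Chebotarev density.

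\begin{theorem}\label{thm:parity}
The sheaf $\cE$ is ramified along $H_\beta$ if and only if $m_\beta$ is odd. Consequently, $\cE$ is geometrically non-trivial if and only if $\cF$ is odd.
\end{theorem}
\begin{proof}
We work over $\bar k$ and ignore Tate twists. The second assertion follows from the first by purity of the branch locus, since an affine space has no connected \'etale double covering for $p\ne2$.

(i) Let $B\subset V$ be a general affine line. We claim that $\ev\colon B\times T\to X$ is properly transversal. The scheme $(V\times T)\times_XSS(\cP)$ has dimension $\dim V+1$, so its part above $B$ has dimension $\le2$. The triples $(f,\tau,[\xi])$ such that $\xi\in SS(\cP)$ kills the tangent vector of $f$ at $\tau$ form a variety of dimension $\le\dim V-1$. Such a $\xi$ is not a multiple of $dt$. So the directions $h$ with $\xi(h(\tau))=0$ form a hyperplane. Thus the non-transversal lines depend on at most $2\dim V-3$ parameters, out of $2\dim V-2$. This proves the claim.

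The line $B$ meets $H_\beta$ transversally at a general point $f$. Choose a coordinate $s$ on $B$ vanishing at $f$, and let $z$ be as in Lemma \ref{lem:simple}. The map $I_\beta\to V$ is unramified at $(f,z)$ because the $2$-jet is simple. Hence $j^1\colon B\times T\to J$ meets $Z_\beta$ transversally at $(0,z)$.

(ii) For a complex $\cA$ on $B$ with generic fiber $\cA_{\bar\eta}$, put
\[
\Art(\cA)=\rank\,\cA_0-\rank\,\cA_{\bar\eta}-\mathrm{Sw}_0\,\cA_{\bar\eta},
\]
with alternating sums understood. This is additive and invariant under duality. It equals $1$ for the skyscraper sheaf of rank $1$ at $0$. For a middle extension sheaf placed in degree $-1$, it is the usual Artin conductor.

Put $\cM=R\pi_*(\cG|_{B\times C})[2]$. By Proposition \ref{prop:G}, the vanishing cycles above $s=0$ are supported at $z$. By Theorem \ref{thm:BS}(3) and (4), $\pm\Art(\cM)$ is the intersection number above $(0,z)$ of the pull-back of $CC(\cP)$ to $(B\times T)\times_XT^*X$ with the locus $\xi(\partial_\tau)=0$, $\xi(\partial_s)=1$. Since $\ev$ is transversal, $\xi(\partial_s)\ne0$ for every non-zero $\xi\in SS(\cP)$ with $\xi(\partial_\tau)=0$. So the second equation only normalizes $\xi$, and the number is the degree above $(0,z)$ of the pull-back of $\pr_1^*\PP(CC(\cP))$ along $j^1$. By the projection formula and (i), we get
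\begin{equation}\label{eq:milnor}
\Art(\cM)=\pm m_\beta.
\end{equation}

(iii) The pairing on $\cG|_{B\times C}$ is perfect. On $B\times T$ this follows from Theorem \ref{thm:BS}(2). Near $B\times S$ the complex is ULA, so it can be checked on the fibers, where it is the duality for middle extensions. Thus $\cM$ carries a perfect skew-symmetric pairing with values in the dualizing complex of $B$. So does $\cN={}^p\cH^0(\cM)$. The perverse sheaves ${}^p\cH^i(\cM)$ and ${}^p\cH^{-i}(\cM)$ are dual, so $\Art(\cM)\equiv\Art(\cN)\bmod2$.

Generically $\cN=\rho[1]$, where $\rho$ is the representation on $H^1$ of the generic fiber. It is orthogonal for the cup product. Let $\cN_1$ be the largest subobject and $\cN/\cN_2$ the largest quotient of $\cN$ supported at $0$. Near $0$, the subquotient $\cN_2/(\cN_1\cap\cN_2)$ is the middle extension of $\rho[1]$. Therefore
\[
\Art(\cN)=a(\rho)+\dim(\cN/\cN_2)+\dim(\cN_1\cap\cN_2),
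\]
where $a(\rho)$ is the Artin conductor at $0$. The pairing identifies $\cN/\cN_2$ with the dual of $\cN_1$. Since $\cN_1$ is a vector space in degree $0$, the induced form on it is alternating. Its kernel is $\cN_1\cap\cN_2$, which therefore has even codimension in $\cN_1$. Together with \eqref{eq:milnor}, this gives $m_\beta\equiv a(\rho)\bmod2$.

(iv) The line $B$ is defined over a finite field. By Grothendieck's monodromy theorem, the action of inertia on $\rho$ is given by an orthogonal representation $\rho_0$ with finite image and a commuting nilpotent operator $N$ in the orthogonal Lie algebra. Then $a(\rho)-a(\rho_0)$ is the rank of $N$ on the invariants of $\rho_0$. These invariants form a non-degenerate subspace, on which $(x,x')\mapsto\langle Nx,x'\rangle$ is alternating, so the rank is even. By Serre's theorem \cite{Ser71}, an orthogonal representation with finite image satisfies $a(\rho_0)\equiv a(\det\rho_0)\bmod2$. Hence $m_\beta\equiv a(\det\rho)\bmod 2$.

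Finally, $\det\rho$ is the generic fiber of $\cE|_B$, because $R^0\pi_*\cG$ and $R^2\pi_*\cG$ are dual on $U$. This character is quadratic, hence tame. Its conductor is $1$ if $\cE$ is ramified along $H_\beta$, and $0$ otherwise.
\end{proof}

\section{Cohomology of quadratic local systems}\label{sec:coh}

In this section, we keep the notation of \ref{V} and work over $\bar k$. We denote by $\cE$ an arbitrary non-trivial lisse sheaf of rank $1$ on $U$ with trivial square. We prove that its cohomology vanishes in low degrees and that the sum of its Betti numbers is at most exponential in $n$.

\subsection{A vanishing theorem}

\begin{theorem}\label{thm:vanishing}
For $n$ large, we have $H^i(U,\cE)=0$ for all $i<n/(20rd)$.
\end{theorem}

The proof is given in \ref{proof:vanishing}. We realize $R\Gamma(U,\cE)$ inside the stalk of a complex at the vertex of a cone. We then find a complete intersection through the vertex on which this complex has small support.

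\subsubsection{}
As in the proof of Theorem \ref{thm:parity}, $\cE$ is ramified along some $H_\beta$. We fix such a $\beta$ and a point $a\in V$. Put
\[
\widetilde V=\{(\lambda,f)\in\A^1\times(\Gamma(\cL)\otimes\bar k)\ :\ f\equiv\lambda\cdot a\bmod M\},\qquad\nu=\dim\widetilde V.
\]
In the coordinates $(\lambda,f-\lambda\cdot a)$, this is a vector space on which $\Gm$ acts with positive weights. The open set $\{\lambda\ne0\}$ is isomorphic to $\Gm\times V$ by $(\lambda,f)\mapsto(\lambda,\lambda^{-1}\cdot f)$. Let $\iota\colon\widetilde U\to\widetilde V$ be the open subset corresponding to $\Gm\times U$. By homogeneity, $(\lambda,f)$ lies in $\widetilde U$ if and only if $\lambda\ne0$ and $j^1f$ does not meet $Z$. Let $\widetilde\cE$ be the pull-back of $\cE$ to $\widetilde U$, and put $\cK=R\iota_*\widetilde\cE$.

\begin{lemma}[cf. \cite{Spr84}]\label{lem:cone}
The stalk $\cK_0$ at the origin is $R\Gamma(\Gm,\Ql)\otimes R\Gamma(U,\cE)$.
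\end{lemma}
\begin{proof}
The right-hand side is $R\Gamma(\widetilde V,\cK)$. Let $\cK'$ be the extension by zero of $\cK|_{\widetilde V\setminus\{0\}}$. We must show that $R\Gamma(\widetilde V,\cK')=0$. The action extends to a map $\A^1\times\widetilde V\to\widetilde V$, which has a section. The pull-back of $\cK'$ by this map is the external product of $\cK'$ with the extension by zero of $\Ql$ from $\Gm$ to $\A^1$. It has no cohomology by the K\"unneth formula.
\end{proof}

\subsubsection{}
Fix an effective divisor $R$ supported on $S$ which bounds the poles of the coefficients of $\Delta$, and let $\delta$ be the weight of $\Delta$. In this subsection, we regard $\Delta(f)$ as a section of $\cL^{\otimes\delta}(R)$ and compute its orders accordingly. We call $(\lambda,f)\in\widetilde V$ \emph{degenerate} if $\Delta(f)=0$ or
\begin{equation}
\sum_{y\in S(\bar k)}\ord_y\Delta(f)+\sum_{y\in T(\bar k),\ \Theta(f)(y)=0}\ord_y\Delta(f)>n/3.
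\end{equation}

\begin{lemma}\label{lem:degenerate}
The degenerate points have codimension at least $n/(6d)-O(1)$ in $\widetilde V$.
\end{lemma}
\begin{proof}
We first note the following fact. Let $P\in\bar k[[\varpi]][\xi_1,\dots,\xi_r]$ have degree $\le d$ and be non-zero modulo $\varpi$. Then
\begin{equation}\label{eq:contact}
\mathrm{codim}\,\{\xi\bmod\varpi^m:P(\xi)\equiv0\bmod\varpi^m\}\ge m/d.
\end{equation}
Indeed, after a linear change of variables, $P$ remains non-zero modulo $\varpi$ for any fixed values of $\xi_2,\dots,\xi_r$. For integral $\xi_1$, its valuation is then $\sum\ord(\xi_1-\alpha)$, summed over its integral roots $\alpha$. So the solutions $\xi_1$ lie in at most $d$ classes modulo $\varpi^{\lceil m/d\rceil}$.

Now fix $\lambda$. If $(\lambda,f)$ is degenerate, there is an effective divisor $G=\sum m_y[y]$ of degree $\lfloor n/3\rfloor$ such that $\Delta(f)$ vanishes on $G$ and $\Theta(f)$ vanishes at the points of $G$ in $T$. For fixed $G$, these conditions depend only on $f$ modulo $M+2G$. By (RR), the conditions at different points are independent.

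At a point $y\in T$ of $G$, the codimension is at least
\[
\max(2,m_y/d)\ge1+m_y/(2d)
\]
by \ref{setup} and \eqref{eq:contact}. At $y\in S$, write $f=\lambda\cdot a+\varpi^e\xi$ in the local trivialization. The part of top degree of $\Delta(f)$ as a polynomial in $\xi$ does not depend on $\lambda$, $a$ or $n$. So this polynomial is divisible only by a bounded power of $\varpi$, and the codimension is at least $m_y/d-O(1)$. The divisors $G$ form finitely many families, with one parameter for each point of $G$ in $T$. The lemma follows by summing.
\end{proof}

\begin{lemma}\label{lem:stalk}
Let $\omega=(\lambda_0,f_0)$ be a non-degenerate closed point of $\widetilde V$. If the $2$-jet of $f_0$ at some $z\in T$ is simple of type $\beta$, then $\cK_\omega=0$.
\end{lemma}
\begin{proof}
The tangent vector of $j^1f_0$ at $z$ is non-zero in the two-dimensional normal space of $Z_\beta$. Choose a $1$-jet $\zeta$ at $z$ which, as a vertical tangent vector of $J$, completes it to a basis. Choose a linear form $l$ on the $1$-jets at $z$ with $l(\zeta)=1$. Let $Y_0$ be the strict henselization at $\omega$ of the smooth hypersurface $l(j^1f(z))=l(j^1f_0(z))$ in $\widetilde V$, and let $(\lambda,f)$ be the universal point on $Y_0$.

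The zero scheme of $\Delta(f)$ in $C\times Y_0$ is finite and flat over $Y_0$. It is the disjoint union of local schemes $E_y$, indexed by the zeros $y$ of $\Delta(f_0)$. Let $E$ be the union of those $E_y$ with $y\ne z$ such that $y\in S$ or $\Theta(f_0)(y)=0$. Then $\deg E\le n/3$. By (RR) and base change, there is a section $h$ of $\bigoplus_i\cL^{\otimes w_i}(-M-2E)$ on $C\times Y_0$ with $1$-jet $\zeta$ at $z$. The map
\[
Y_0\times\A^1\to\widetilde V,\qquad s\mapsto(\lambda,f+sh)
\]
is an isomorphism on tangent spaces at $(\omega,0)$. So it identifies the strict henselization $Y$ of its source with that of $\widetilde V$ at $\omega$.

We determine the common zeros of $\Delta(f+sh)$ and $\Theta(f+sh)$ over $Y$. For $E_y\subset E$, the piece at $y$ of the zero scheme of $\Delta(f+sh)$ contains the pull-back of $E_y$ and has the same degree, so the two are equal. On $E\cap(T\times Y_0)$ both $h$ and $h'$ vanish, so $\Theta(f+sh)=\Theta(f)$ there. On the other pieces with $y\neq z$, the function $\Theta(f+sh)$ is invertible. Near $j^1f_0(z)$, the scheme $Z$ is defined by two equations. By the choice of $\zeta$, their pull-backs by $j^1(f+sh)(\tau)$ have invertible Jacobian matrix with respect to $(s,\tau)$. So they define a section $s=s_0$, $\tau=\tau_0$ over $Y_0$. We put $u=s-s_0$.

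Let $U_0\subset Y_0$ be the set where $\lambda\ne0$ and $\Theta(f)$ has no zero on $E\cap(T\times Y_0)$. It is open, since $\cD$ is finite over $V$. We have shown that
\begin{equation}
Y\times_{\widetilde V}\widetilde U=(Y\times_{Y_0}U_0)\setminus\{u=0\}.
\end{equation}
We may assume that $U_0$ is not empty. The generic point of the divisor $u=0$ maps to that of $\Gm\times H_\beta$, so $\widetilde\cE$ is ramified along this divisor. Let $\mathcal Q$ be the quadratic Kummer sheaf on $\Gm$. By purity, $\widetilde\cE\otimes u^*\mathcal Q$ extends to a lisse sheaf on $Y\times_{Y_0}U_0$. By smooth base change,
\[
H^1(U_0,\mathbb Z/2)\xrightarrow{\ \simeq\ }H^1(Y\times_{Y_0}U_0,\mathbb Z/2),
\]
so this extension comes from a sheaf $\cE_0$ on $U_0$. Thus $\widetilde\cE$ is the pull-back of $\cE_0\boxtimes\mathcal Q$ by $(\pr,u)$, and this map again identifies $Y$ with the strict henselization of $Y_0\times\A^1$. By the K\"unneth formula, $\cK_\omega$ is the tensor product of $R\Gamma(U_0,\cE_0)$ with the cohomology of $\mathcal Q$ on the punctured strict henselization of $\A^1$ at $0$. The second factor is zero.
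\end{proof}

\subsubsection{Proof of Theorem \ref{thm:vanishing}}\label{proof:vanishing}
Put $m=\lceil n/(20rd)\rceil$. Since $Z_\beta$ dominates $T$, Lemma \ref{lem:simple} gives distinct points $z_1,\dots,z_m\in T$ and simple $2$-jets $\gamma_i$ of type $\beta$ at $z_i$. They are non-zero, because $Z_\beta$ contains the zero section of $J\to T$. Define
\[
\Lambda=\{(\lambda,f,\mu)\in\widetilde V\times\A^m:\ \text{the $2$-jet of $f$ at $z_i$ is $\mu_i\cdot\gamma_i$ for all $i$}\}.
\]
It contains the origin and is defined by $3rm$ equations. By (RR), it is an affine bundle over the space of $(\lambda,\mu)$, and $\dim\Lambda=\nu+m-3rm$. The map $\Lambda\to\widetilde V$ has finite fibers.

Let $\cK_\Lambda$ be the pull-back of $\cK$. By Lemma \ref{lem:stalk}, its stalk at a closed point vanishes unless $\mu=0$ or $(\lambda,f)$ is degenerate. The first locus has dimension $\nu-3rm$. By Lemma \ref{lem:degenerate}, the second has dimension at most $\nu-n/(6d)+O(1)$, which is less than $\nu-3rm$ for large $n$. Hence
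\begin{equation}\label{eq:support}
\dim\mathrm{Supp}\,\cK_\Lambda\le\dim\Lambda-m.
\end{equation}

The complex $\cK[\nu]$ lies in ${}^pD^{\ge0}(\widetilde V)$, so its pull-back to $\widetilde V\times\A^m$, shifted by $[m]$, lies in ${}^pD^{\ge0}$. Restriction to the zero scheme of a function, followed by $[-1]$, preserves ${}^pD^{\ge0}$ by \cite[4.1.10]{BBD82}. Applying this $3rm$ times gives $\cK_\Lambda[\dim\Lambda]\in{}^pD^{\ge0}(\Lambda)$. An object of ${}^pD^{\ge0}$ supported in dimension $\le b$ has no cohomology sheaves in degrees $<-b$. By \eqref{eq:support}, we obtain $\cH^i(\cK_\Lambda)=0$ for $i<m$. Taking the stalk at the origin and using Lemma \ref{lem:cone}, we get $H^i(U,\cE)=0$ for $i<m$. \qed

\subsection{Betti numbers}

\begin{proposition}\label{prop:betti}
We have $\sum_i\dim H^i(U,\cE)=O\bigl(n\,(4d+13)^{(r+4d)wn}\bigr)$.
\end{proposition}
\begin{proof}
Let $U_j$ be the intersection of $U$ with the $j$-dimensional member of a general flag of affine subspaces of $V$, and put $U_{-1}=\emptyset$. By Deligne's weak Lefschetz theorem \cite[Corollary 3.4.1]{Kat93}, the map $H^i(U_j,\cE)\to H^i(U_{j-1},\cE)$ is bijective for $i<j-1$ and injective for $i=j-1$. Since the $U_j$ are affine, it follows that
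\[
\dim H^j(U,\cE)\le\dim H^j(U_j,\cE)\le|\chi(U_j,\cE)|+|\chi(U_{j-1},\cE)|.
\]
The monodromy group of $\cE$ has order prime to $p$, so $\chi(U_j,\cE)=\chi_c(U_j,\Ql)$ by Poincar\'e duality and Deligne's theorem \cite{Ill81}. It remains to bound this Euler characteristic. We use Bombieri's estimate \cite{Bom78} for the total degree of a zeta function. It implies that a closed subscheme of $\A^N$ defined by $N'$ equations of degree $\le D$ satisfies
\begin{equation}\label{eq:bombieri}
|\chi_c|\le(4D+9)^{N+N'}.
\end{equation}

We now regard $\Delta(f)$ and $\Theta(f)$ as rational functions. Let $\theta$ be the weight of $\Theta$, so that $\delta,\theta\le dw$. There is a divisor $A_1=\delta A+O(1)$ supported on $S$ such that, for all $f\in V$, the function $\Delta(f)$ is a section of $\cO(A_1)$ without zeros on $S$. There is also a divisor $A_2=\theta A+O(1)$ supported on $S$ such that $\Theta(f)$ is always a section of $\cO(A_2)$. Choose a bounded divisor $A_3$ supported on $S$ with $\deg A_3>2g_C-2$ and $A_1+A_2+A_3\ge0$. Let $U_j'$ be the scheme of triples $(f,b_1,b_2)$, with $f$ in the $j$-th member of the flag, such that
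\[
b_1\Delta(f)+b_2\Theta(f)=1,\qquad b_1\in H^0(\cO(A_2+A_3)),\quad b_2\in H^0(\cO(A_1+A_3)).
\]
There is no solution if $f\notin U$. If $f\in U$, the Koszul complex
\[
0\to\cO(A_3)\to\cO(A_2+A_3)\oplus\cO(A_1+A_3)\to\cO(A_1+A_2+A_3)\to0
\]
is exact, and it remains exact on global sections. So $U_j'\to U_j$ is a torsor under the vector space $H^0(\cO(A_3))$, and $\chi_c(U_j')=\chi_c(U_j)$.

The scheme $U_j'$ is defined by at most $2dwn+O(1)$ equations of degree $\le d+1$ in at most $(r+2d)wn+O(1)$ variables. We conclude by \eqref{eq:bombieri}.
\end{proof}

\begin{corollary}\label{cor:sum}
If $\cF$ is odd and $q>q_0$, there is $c>0$ such that
\[
\sum_{f\in U(k)}W(f)=O(q^{\dim V-cn}).
\]
If $\cF$ is even, then $W$ is constant on $U(k)$.
\end{corollary}
\begin{proof}
We use the sheaf $\cE$ of \ref{E}. If $\cF$ is even, then $\cE$ is geometrically trivial by Theorem \ref{thm:parity}, so its trace function is constant. If $\cF$ is odd, then $\cE$ is geometrically non-trivial. By Theorem \ref{thm:vanishing} and Poincar\'e duality, $H^i_c(U_{\bar k},\cE)=0$ for $i>2\dim V-n/(20rd)$. The group $H^i_c$ has weights $\le i$ by \cite{Del80}. By the trace formula and Proposition \ref{prop:betti}, the sum is
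\[
O\bigl(n\,(4d+13)^{(r+4d)wn}q^{\dim V-n/(40rd)}\bigr)=O\bigl(n\,(q_0/q)^{n/(40rd)}q^{\dim V}\bigr).\qedhere
\]
\end{proof}

\section{Equidistribution of root numbers}

\subsection{Removing the non-transversal sections}
\subsubsection{}
We use the following result of Poonen \cite[Lemma 5.1]{Poo03}. Consider two polynomials in several variables over $k[t]$ which are relatively prime over $k(t)$. Then the arguments at which their values have a common prime factor of degree $\ge b$ have upper density tending to $0$ as $b\to\infty$. The density is taken over boxes all of whose sides tend to infinity. The substitution of $p$-th powers in the next proof is also taken from \cite{Poo03}.

\begin{lemma}\label{lem:sieve}
Let $P_1,P_2\in K[x,y]$ be relatively prime and let $\eta>0$. There is a finite set $S$ of places such that, for $n$ large, the proportion of $f\in\Gamma(\cL)$ for which $P_1(f,f')$ and $P_2(f,f')$ have a common zero outside $S$ is at most $\eta$.
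\end{lemma}
\begin{proof}
Let $b_1,\dots,b_N$ be a basis of $K$ over $k(t)$. By separability, $b_1^p,\dots,b_N^p$ is also a basis. After dividing the $b_l$ by a fixed element of $k[t]$, we can write each $f\in\Gamma(\cL)$ as $f_i=\sum_lg_{il}b_l^p$, where $g_{il}\in k[t]$ has degree $\le w_i\kappa+O(1)$. Write $g_{il}=\sum_{j=0}^{p-1}t^ju_{ijl}^p$ with $u_{ijl}\in k[t]$. Since $n=N\kappa+O(1)$, the map $f\mapsto(u_{ijl})$ embeds $\Gamma(\cL)$ in a box of cardinality $O(\#\Gamma(\cL))$. Putting $v_{ij}=\sum_lu_{ijl}b_l$, we have
\[
f_i=\sum_jt^jv_{ij}^p,\qquad f_i'=\sum_jjt^{j-1}v_{ij}^p.
\]
These formulas define a flat morphism $\A_K^{pr}\to\A_K^{2r}$. So $P_1$ and $P_2$ remain relatively prime as polynomials in the $v_{ij}$.

Their norms to $k(t)$ are polynomials in the $u_{ijl}$. Over an algebraic closure, after a linear change of variables, each norm is a product of conjugates in disjoint sets of variables. Hence the two norms are relatively prime. A common zero of $P_1(f,f')$ and $P_2(f,f')$ at a place of large degree gives a common prime factor of large degree of the values of the norms. Poonen's result finishes the proof.
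\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}
Let $\eta>0$. Choose $S$ as in \ref{setup}, and so large that Lemma \ref{lem:sieve} holds for the pairs $(\Delta,\Theta)$ and $(x_1,x_2)$. By Lemma \ref{lem:good}, we can choose $e\ge w$ such that all but a proportion $\eta$ of the classes modulo $M'=e\sum_{v\in S}[v]$ are good. For large $n$, these classes all have the same cardinality. The union $\Omega$ of the sets $U(k)$ attached to the good classes then has proportion at least $1-2\eta$ in $\Gamma(\cL)$.

If $\cF$ is even, then $W$ depends only on $f\bmod M'$ on $\Omega$, by Corollary \ref{cor:sum}. This proves (2).

Assume that $\cF$ is odd and $q>q_0$. We may take $M'\ge M$. By Corollary \ref{cor:sum}, the sum of $W$ over any union of classes modulo $M'$ has absolute value at most $(2\eta+o(1))\#\Gamma(\cL)$. This proves the first assertion of (1).

Minimality at the points of $S$ depends only on $f\bmod M'$. If $f$ fails to be minimal at a point of $T$, then $f_1$ and $f_2$ have a common zero there, which happens for a proportion at most $\eta$. Hence the sum of $W$ over the minimal elements is $o(\#\Gamma(\cL))$. The same argument shows that the proportion of minimal elements tends to $\prod_v(1-q^{-(w_1+\dots+w_r)\deg v})$, which is positive as $r\ge2$. The elements with $\Delta(f)=0$ lie outside $\Omega$, so their proportion tends to $0$. The second assertion of (1) follows. \qed

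\subsection{Applications}
\subsubsection{Proof of Corollary \ref{cor:main}}
In each case we apply Theorem \ref{thm:main}(1) and Lemma \ref{lem:criterion}. Recall that if an abelian variety has semi-abelian reduction of toric rank $a$, then inertia acts unipotently, hence tamely, on its Tate module, with invariants of codimension $a$ \cite[IX]{SGA7}.

(1) Take the weights $4,6,\dots,4g+2$. Let $\cF$ be the Tate module of the Jacobian, and let $\Delta$ be a reduced equation over $\mathbb F_p$ of the discriminant locus. This locus consists of the polynomials $(z-\alpha)^2h(z)$ with $h=z^{2g-1}+2\alpha z^{2g-2}+\cdots$, so it is geometrically irreducible. For $g\ge2$, a general such $h$ is squarefree and $h(\alpha)\neq0$. The corresponding curve is irreducible with one node, so the toric rank is $1$. Thus $\cF$ is odd and $d=\deg\Delta\le4g$.

(2) Take all weights equal to $1$ on the space of forms of degree $m$. Let $\cF$ be the sheaf of $N$-th cohomology groups twisted by $(N+1)/2$, and let $\Delta$ be a reduced equation over $\mathbb F_p$ of the discriminant locus. This locus is geometrically irreducible, and its general member has a single ordinary double point. By the Picard--Lefschetz formula, inertia acts by transvections. They are non-trivial because the vanishing cycles are conjugate and span $H^N\ne0$ \cite[XV, XVII, XVIII]{SGA7}. Thus $\cF$ is odd and $d\le(N+2)(m-1)^{N+1}$.

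(3) Take $r=2$, $w_1=w_2=1$ and $u=x_1/x_2$. Let $\cF$ be the Tate module of $A$ with the pairing given by a polarization, and let $\Delta$ be a squarefree binary form vanishing at the points of bad reduction. The given point defines a divisor as in Lemma \ref{lem:criterion}(2). \qed

\begin{example}
The criterion also applies when the odd conductor comes from wild ramification. Let $\cA$ be a lisse sheaf on a dense open subset of $\PP^1_k$ with a perfect alternating pairing into $\Ql(1)$, and let $\cF$ be its pull-back by $x_1/x_2$. By Theorem \ref{thm:BS}(3), the components of $CC(\cP)$ whose base is a divisor are the conormal bundles of the fibers of $x_1/x_2$ above the singular points of $\cA$. Their multiplicities are, up to sign, the Artin conductors of $\cA$. Suppose that one of these conductors is odd. Then $\cF$ is odd by Lemma \ref{lem:criterion}(1). Hence, for $q>q_0$, the root numbers of the pull-backs of $\cA$ by the maps $C\to\PP^1$ of degree $n$ become equidistributed as $n\to\infty$.
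\end{example}

\end{document}
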